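\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\bb}{\mathbf{b}}
\renewcommand{\subsection}{\par\vspace{1ex}\noindent
\stepcounter{subsection}({\sc\thesection\alph{subsection}})\ }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Vanishing cycles and Chisini's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
By applying Hurwitz moves to repeated vanishing cycles, we show that the
symplectic version of Chisini's conjecture is false: a single cuspidal
symplectic curve in $\CP^2$ can be the branch curve of any finite number of
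inequivalent generic coverings, with arbitrarily prescribed degrees $\geq 3$.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the question of whether a generic branched covering of
$\CP^2$ can be recovered from its branch curve. For algebraic coverings,
Chisini \cite{chisini} conjectured that it can as soon as the degree is at least
five; there are exceptions in degrees three and four \cite{catanese}. Work of
Kulikov \cite{kulikov99} and Nemirovski \cite{nemirovski} proves this in degrees
$\geq 12$, and it also holds for generic linear projections \cite{kulikov08}.
The question became a symplectic one when Auroux \cite{auroux00} showed that every
closed integral symplectic four-manifold is a branched cover of $\CP^2$. In his
list of open problems \cite[\S 3.2]{auroux04}, the assumption that Chisini's
conjecture extends to the symplectic case is what turns the classification of such
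manifolds into one of plane curves. The algebraic proofs use the Hodge index
theorem, and do not carry over.

We will show that the extension is false in every degree. {\em For any integers
$N_1,\dots,N_k \geq 3$, repetitions allowed, there is an irreducible symplectic
curve in $\CP^2$, with no singularities other than ordinary cusps, which is the
branch curve of $k$ pairwise inequivalent symplectic coverings of degrees
$N_1,\dots,N_k$} (Theorem \ref{th:chisini}). This follows from an existence
theorem for cuspidal curves whose complements have prescribed quotient groups
(Theorem \ref{th:groups}). The closest earlier results that I know are
Moishezon's non-algebraic cuspidal curves \cite{moishezon,adk}, which refute a
different statement of Chisini; the examples of Manfredini and Pignatelli
\cite{mp}, which need worse singularities than nodes and cusps; and Kulikov's
realization of groups by symplectic curves with ordinary multiple points
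\cite{kulikov04}.

As in Seidel's paper \cite{seidel}, a fibration is handled
through a distinguished basis of vanishing cycles up to Hurwitz moves. His
final computation lists each cycle twice, so that a sequence of such moves carries
out the desired Dehn twists. We use a similar device for fibrations with
zero-dimensional fibres, where no Floer theory is needed. A repeated cycle can be
twisted without disturbing its neighbours, and this lets us trade a large supply
of copies of one cycle for any others that we need.

After translating the problem into one about factorizations of the full twist, we
collect some local identities for repeated cycles. They give a factorization with
a few negative factors. The main step is to confine those to a fixed number of
strands, while the number of spare positive factors grows quadratically. Several
conjugates of this factorization then cancel each other's negative factors. The
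use of conjugated central factorizations goes back to the stable classifications
in \cite{kk,auroux05}. There, however, one starts with a positive factorization
having the required monodromy, and here its existence is the whole difficulty.

The result has limits. It says nothing new about algebraic coverings, nor about
the particular coverings obtained from the asymptotic construction in
\cite{auroux00}. Coverings of different degrees have non-homeomorphic total spaces,
but for equal degrees we only prove that the coverings are inequivalent.

\section{Picard-Lefschetz theory in dimension zero}

\subsection{}
A {\bf symplectic covering} is a map $X \to \CP^2$ from a closed connected oriented
four-manifold which is locally modelled on $(u,v) \mapsto (u,v)$, $(u^2,v)$ or
$(u^3-uv,v)$. The charts must preserve orientations, and in the target the
Fubini-Study form must be positive on their complex lines. Then $X$ carries a
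symplectic form, canonical up to isotopy \cite[Proposition 3.2]{auroux04}. Two
coverings are equivalent if they are isomorphic over $\CP^2$.

Let $D \subset \CP^2$ be a symplectic curve whose only singularities are ordinary
cusps. Suppose that $\pi_1(\CP^2 \setminus D) \to S_N$ is onto, takes meridians to
transpositions, and takes the two standard local generators at each cusp to
non-commuting ones. Then it is the monodromy of a symplectic covering of degree
$N$ with branch curve $D$. Equivalent coverings have conjugate monodromies; see
\cite[\S 3.1]{auroux04}.

Over a generic line, a covering is a Lefschetz fibration whose fibre consists of
$N$ points. A vanishing cycle is a pair of points, its Dehn twist is a
transposition, and a distinguished basis is a tuple of transpositions. As the line
moves, two equal cycles come together at a tangency with $D$, and two cycles
meeting in one point come together at a cusp. To deal with several coverings at
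once, we replace $S_N$ by a more general group.

\subsection{}
Until the end of Section \ref{sec:cancel}, $G$ is a group generated by involutions
$a,b_1,\dots,b_l$, $l \geq 1$, such that each $ab_i$ has order three. Thus
$H_i = \langle a,b_i \rangle$ is a copy of $S_3$. The conjugates of $a$, which
include the $b_i$, will be called {\bf cycles}. Two cycles are {\bf adjacent} if
they are distinct involutions in a conjugate of some $H_i$. A {\bf configuration}
is a tuple $\y = (y_1,\dots,y_n)$ of cycles; it is closed if $y_1 \cdots y_n = 1$.
The braid group $\Br_n$ acts on configurations from the right by Hurwitz moves,
\[
(\dots,y_i,y_{i+1},\dots) \cdot \sigma_i = (\dots,y_iy_{i+1}y_i^{-1},y_i,\dots).
\]
We write $\Stab(\y)$ for the stabilizer, and $\Delta_n^2$ or just $\Delta^2$ for the
full twist, which is central.

\begin{definition}
A half-twist $\beta\sigma_i\beta^{-1}$ is admissible for $\y$ if the entries $i,i+1$
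of $\y \cdot \beta$ are equal. A cube $\beta\sigma_i^3\beta^{-1}$ is admissible if
they are adjacent. The monoid generated by admissible half-twists and cubes is
denoted by $P(\y) \subset \Stab(\y)$. For $g,h \in \Stab(\y)$, write $g \geq h$ if
$gh^{-1} \in P(\y)$.
\end{definition}

Clearly $\beta P(\y \cdot \beta) \beta^{-1} = P(\y)$. This has three consequences,
which will be used throughout. First, $\geq$ is a preorder on $\Stab(\y)$ that is
compatible with multiplication on both sides, so inequalities can be multiplied.
Second, $g \geq h$ on $\y \cdot \beta$ implies
$\beta g\beta^{-1} \geq \beta h \beta^{-1}$ on $\y$. Third, an inequality on a block
of consecutive entries of $\y$ remains valid on $\y$.

\begin{prop} \label{th:realize}
Let $\y$ be a closed configuration of length $d$ whose entries generate $G$. Suppose
that $\Delta_d^2$ is a product of admissible factors, of which $\kappa$ are cubes.
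Then there is an irreducible symplectic curve $D \subset \CP^2$ of degree $d$, with
$\kappa$ ordinary cusps and no other singularities, and a surjection
$\pi_1(\CP^2 \setminus D) \to G$ which takes meridians to cycles, and the two local
generators at each cusp to adjacent cycles.
\end{prop}

\begin{proof}
Any factorization of $\Delta_d^2$ into conjugates of $\sigma_1$ and $\sigma_1^3$ is the
braid monodromy of a Hurwitz curve $D$ of degree $d$. The half-twists correspond to
simple tangencies with a pencil of lines, and the cubes to ordinary cusps
\cite{moishezon,kk}. Rescaling makes $D$ symplectic \cite[\S 3.3]{auroux04}. By the
Zariski-van Kampen theorem, $\pi_1(\CP^2 \setminus D)$ is generated by a tuple of
$d$ meridians. The relations say that their product is $1$, and that each factor
fixes the tuple. Hence the tuple can be mapped to $\y$. The local generators at the
cusp belonging to $\beta\sigma_i^3\beta^{-1}$ go to the entries $i,i+1$ of
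$\y \cdot \beta$.

Since cusps have only one branch, distinct components of $D$ would be disjoint.
That is impossible, because each component has positive degree.
\end{proof}

\section{Repeated cycles}

\subsection{}
We begin by repeating an entire closed configuration $\w = (w_1,\dots,w_n)$. Identify
$\Br_n$ with the subgroup of $\Br_{2n}$ on the first $n$ strands, and write $\bar g$
for the copy of $g \in \Br_n$ on the last $n$ strands. The following is a version of
Kulikov's doubling formula \cite{kulikov04}.

\begin{lemma} \label{th:double}
Put $t = \Delta_n^2$. On $(\w,\w)$ one has, for any $g,h \in \Stab(\w)$,
\[
\Delta_{2n}^2 \geq t^2\,\bar t^{\,2}, \qquad\qquad
\Delta_{2n}^2\, g\, \bar h \geq t^4\, h\, g.
\]
Both inequalities use only half-twists.
\end{lemma}

\begin{proof}
Let $\eta = \sigma_{n-1} \cdots \sigma_1$, so that $\eta^n = t$. Because $\w$ is
closed, $\w \cdot \eta = (w_n,w_1,\dots,w_{n-1})$. In particular $t$ fixes $\w$.
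Taking indices modulo $n$, the entries $n$ and $n+1$ of
$(\w,\w) \cdot \eta^j \bar\eta^{j+1}$ both equal $w_{-j}$. Therefore
\[
h_j = (\eta^j\bar\eta^{j+1})\, \sigma_n\, (\eta^j\bar\eta^{j+1})^{-1}
\]
is admissible. Let $\zeta = \sigma_{2n-1} \cdots \sigma_1 = \bar\eta\sigma_n\eta =
h_0\,\eta\bar\eta$, and $\theta = \zeta^n$. Then
\[
\theta = h_0h_1 \cdots h_{n-1}\, t\, \bar t \;\geq\; t\,\bar t,
\qquad \theta^2 = \Delta_{2n}^2,
\]
which proves the first inequality.

Since $\zeta\sigma_i\zeta^{-1} = \sigma_{i-1}$ for $i \geq 2$, conjugation by $\theta$
takes $\bar g$ to $g$. As $\theta^2$ is central, it also takes $g$ to $\bar g$. The
braid $S = \theta\,\bar t^{-1}$ has the same two properties. Moreover $S \geq t$ and
$\Delta_{2n}^2 = S^2\, t\,\bar t$. Hence
\[
\Delta_{2n}^2\, g\,\bar h = S^2\, (\bar t\, \bar h)(tg) = S\,(th)\,S\,(tg)
\geq t^4hg. \qedhere
\]
\end{proof}

\subsection{}
Next we repeat individual cycles. A configuration is {\bf doubled} if it is of the
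form
\[
[c_1,\dots,c_m] = (c_1,c_1,\dots,c_m,c_m).
\]
It is then closed, and we refer to the strands $2i-1,2i$ as the $i$-th pair. Put
\[
s_i = \sigma_{2i-1}, \qquad S_i = \sigma_{2i}\sigma_{2i-1}\sigma_{2i+1}\sigma_{2i}.
\]
Each $s_i$ is admissible. The $S_i$ generate the image of the cabling map
$\Br_m \to \Br_{2m}$. A cabled braid acts on doubled configurations by permuting the
$c_i$, and conjugation by it permutes the $s_i$ accordingly. For $i<j$ define the
crossing
\[
X_{ij} = (S_{j-1} \cdots S_{i+1})\, S_i^2\, (S_{j-1} \cdots S_{i+1})^{-1}.
\]
Crossings fix every doubled configuration and commute with all the $s_i$. Cabling the
usual expression for the full twist gives
\begin{equation} \label{eq:twist}
\Delta_{2m}^2 = \prod_{j=2}^m (X_{1j} \cdots X_{j-1,j}) \cdot \prod_{i=1}^m s_i^2.
\end{equation}

We also need to move one pair around single strands. For a doubled configuration
$(y_1,\dots,y_n,c,c)$, define $x_1,\dots,x_n \in \Br_{n+2}$ by
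\[
x_n = \sigma_n\sigma_{n+1}^2\sigma_n, \qquad x_i = \sigma_i^{-1}x_{i+1}\sigma_i.
\]
These are the standard pure braids $A_{i,n+1} \in \Br_{n+1}$ with the last strand
doubled. They commute with $\sigma_{n+1}$. For $i<n$, the braid $\sigma_i$ commutes
with $x_ix_{i+1}$, and with $x_j$ for $j \neq i,i+1$. The product $x_{2i-1}x_{2i}$ is
the crossing of the $i$-th pair with the last one. Finally, the definition of the
Hurwitz action gives
\begin{equation} \label{eq:push}
(y_1,\dots,y_n,c,c) \cdot x_i^{\pm 1} = (y_1,\dots,y_n,\, y_icy_i,\, y_icy_i).
\end{equation}
This is the zero-dimensional form of twisting a repeated vanishing cycle. It has the
following consequence, which is classical in the theory of Hurwitz spaces.

\begin{lemma} \label{th:change}
Let $\w$ be a doubled configuration whose entries generate $G$. For any cycles
$c_1,\dots,c_p$ there is a braid which takes $(\w,[c_1,\dots,c_p])$ to
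$(\w,[a,\dots,a])$, and which commutes with the half-twists $s_j$ of the last $p$
pairs.
\end{lemma}

\begin{proof}
Use a cabled braid to bring one of those pairs next to $\w$. By \eqref{eq:push}, a word
in the $x_i$ conjugates its cycle by any desired element of $G$, so we can turn it
into $a$. Undo the cabled braid, and repeat for the other pairs.
\end{proof}

\begin{lemma} \label{th:cross}
On a doubled configuration $[c_1,\dots,c_m]$:
\begin{itemize}
\item[(i)] if $c_i = c_j$ then $X_{ij} \geq s_i^2s_j^2$, using only half-twists;
\item[(ii)] if $c_i,c_j$ are adjacent then $X_{ij} \geq s_i^{-1}s_j^{-1}$, using
three cubes and one half-twist.
\end{itemize}
\end{lemma}

\begin{proof}
After conjugating by a cabled braid, we may assume that $m = 2$. Part (i) follows
from \eqref{eq:twist} and the first inequality in Lemma \ref{th:double}. For (ii),
write $X_{12} = x_1x_2 = (x_1x_2^{-1})\,x_2^2$. The first factor is
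$(x_1\sigma_1x_1^{-1})\sigma_1^{-1}$, which is $\geq \sigma_1^{-1}$ by \eqref{eq:push}.
For the second, work in $\langle \sigma_2,\sigma_3 \rangle \cong \Br_3$, where
$x_2 = \Delta_3^2\sigma_3^{-2}$. Since $\sigma_2^3\sigma_3$ is conjugate to
$(\sigma_2\sigma_3)^2$, its cube is $\Delta_3^4$. Therefore
\[
x_2^2\,\sigma_3 = (\sigma_2^3\sigma_3)^3\sigma_3^{-3} =
\sigma_2^3 \cdot \sigma_3\sigma_2^3\sigma_3^{-1} \cdot \sigma_3^2\sigma_2^3\sigma_3^{-2}.
\]
These three cubes are admissible, so $x_2^2 \geq \sigma_3^{-1}$.
\end{proof}

The last identity is the regeneration of a tangency into three cusps, familiar from
the work of Moishezon and Teicher \cite{mt}.

\subsection{}
Cycles which are neither equal nor adjacent can still be made to cross, if we permit
negative factors of a restricted kind. Call a half-twist {\bf standard} for $\y$ if it
is $\beta s_i\beta^{-1}$ with $\y \cdot \beta$ doubled. By composing $\beta$ with a
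cabled braid, one can always take $i = 1$. Standard half-twists are admissible, and
generate a normal subgroup $K(\y) \subset \Stab(\y)$. Hence $P(\y)K(\y)$ is a monoid,
invariant under conjugation by $\Stab(\y)$.

\begin{lemma} \label{th:detour}
Let $\y = [b,z,c]$, with $zbz$ adjacent to $c$. Then $X_{13} \in P(\y)K(\y)$.
\end{lemma}

\begin{proof}
Put $q = X_{13} = x_1x_2$ and $u = qx_3q^{-1}$. Then
\begin{equation} \label{eq:detour}
q = (ux_4^{-1})\,(x_4x_3^{-1})\,(x_3qx_3^{-1}).
\end{equation}
We consider the three factors from right to left.

By \eqref{eq:push}, $\y \cdot x_3 = [b,z,zcz]$, and $b$ is adjacent to $zcz$. Apply Lemma
\ref{th:cross}(ii) to that configuration and conjugate by $x_3$, which commutes with
$s_1$ and $s_3$. This gives $x_3qx_3^{-1} \geq s_1^{-1}s_3^{-1}$ on $\y$.

The middle factor is $\sigma_3\,(x_3\sigma_3x_3^{-1})^{-1}$. Both half-twists here are
standard, so it lies in $K(\y)$.

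For the first factor take $\beta = \sigma_2\sigma_1^2\sigma_2 = \Delta_3^2\sigma_1^{-2}$.
Conjugation by $\Delta_3^{-2}$ acts on $x_1,x_2,x_3$ as conjugation by $x_1x_2x_3$.
Hence $\beta^{-1}x_3\beta = u$, while $\beta$ commutes with $x_4$. It follows that
$h = \beta^{-1}\sigma_3\beta$ satisfies $huh^{-1} = x_4$, which means that
\[
ux_4^{-1} = (uhu^{-1})\,h^{-1}.
\]
Now $\y \cdot \beta^{-1} = [zbz,z,c]$ is doubled, so $h$ is standard. The braid $u$
changes only the last pair of $\y$, so $uhu^{-1}$ is standard as well. Thus the first
factor also lies in $K(\y)$.
\end{proof}

\section{Cancellation} \label{sec:cancel}

\subsection{}
Let $z_i = b_iab_i$ be the third involution in $H_i$. From now on we fix
\[
\bb = [b_1,z_1,\dots,b_l,z_l], \qquad m = 2l, \qquad t = \Delta_{2m}^2, \qquad
e = s_1 \cdots s_m.
\]
The entries of $\bb$ generate $G$, and each of them is adjacent to $a$.

\begin{lemma} \label{th:deficit}
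There are standard half-twists $\ell_1,\dots,\ell_L$ for $\bb$ such that
$t\,\ell_1 \cdots \ell_L \geq 1$.
\end{lemma}

\begin{proof}
We claim that every crossing lies in $P(\bb)K(\bb)$. For the two pairs $b_i,z_i$ this
is Lemma \ref{th:cross}(ii). Otherwise the cycles involved are $b \in \{b_i,z_i\}$ and
$c \in \{b_j,z_j\}$, with $i \neq j$. Let $z$ be the other element of $\{b_i,z_i\}$.
Then $zbz = a$ is adjacent to $c$. Choose a cabled braid $\beta$ which brings the pairs
$b,z,c$ to the first three positions. Lemma \ref{th:detour} shows that
$\beta X_{13}\beta^{-1} \in P(\bb)K(\bb)$. Our crossing involves the same two pairs, so
it is conjugate to $\beta X_{13}\beta^{-1}$ by a pure cabled braid, and such a braid
fixes $\bb$. This proves the claim.

By \eqref{eq:twist}, $t$ is then $\geq$ some word in standard half-twists and their
inverses. Deleting the positive letters from that word preserves the inequality.
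\end{proof}

We now add many copies of $a$. This produces a surplus of half-twists, and at the same
time we can move everything negative onto a single copy of $\bb$.

\begin{lemma} \label{th:local}
Consider $(\bb,\bb,[a,\dots,a])$, with $p \geq 2m$ pairs in the last block. Let $f$ be
the product of the half-twists $s_j$ of those $p$ pairs. Then
\[
\Delta^2 \geq t^4e^{-2p}\, f^p,
\]
where $t$ and $e$ act on the first copy of $\bb$. The inequality uses $6mp$ cubes.
\end{lemma}

\begin{proof}
Expand $\Delta^2$ by \eqref{eq:twist}. The terms which involve only the first $2m$ pairs
multiply to $\Delta_{4m}^2$. Apply Lemma \ref{th:cross}(ii) to the $2mp$ crossings
between one of those pairs and a pair in the last block. Apply Lemma \ref{th:cross}(i)
to the crossings within the last block. Each of the first $2m$ pairs acquires the
exponent $-p$. Each pair in the last block ends up with the exponent
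$2 + 2(p-1) - 2m \geq p$. Therefore
\[
\Delta^2 \geq \Delta_{4m}^2\, e^{-p}\, \bar e^{\,-p}\, f^p \geq t^4e^{-2p}f^p,
\]
where the second step is Lemma \ref{th:double} with $\w = \bb$ and $g = h = e^{-p}$.
\end{proof}

\subsection{}
For $M \geq 3$, let $\y_M = (\bb,\dots,\bb)$ consist of $M+1$ copies of $\bb$, numbered
$0,\dots,M$. Given $g \in \Br_{2m}$, write $g^{(j)}$ for the same braid acting on the
$j$-th copy. Put $p = m(M-1)$, which is $\geq 2m$.

\begin{lemma} \label{th:spread}
Let $\lambda$ be any standard half-twist for $\bb$, and $1 \leq i \leq M$. Then, on
$\y_M$,
\[
\Delta^2 \geq (t^4e^{-2p})^{(i)} \prod_{j \neq 0,i} (\lambda^p)^{(j)}.
\]
The inequality uses $6mp$ cubes.
\end{lemma}

\begin{proof}
The cabled braids which permute the copies of $\bb$ as blocks fix $\y_M$, and
conjugation by them permutes the $g^{(j)}$. Since $\Delta^2$ is central, we may
therefore assume that copy $i$ stands first and copy $0$ second.

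Write $\lambda = \beta s_1\beta^{-1}$ with $\bb \cdot \beta$ doubled. The braid
$\beta' = \prod_{j \neq 0,i} \beta^{(j)}$ takes $\y_M$ to
$(\bb,\bb,\bb \cdot \beta,\dots,\bb \cdot \beta)$, where the last $M-1$ blocks together
consist of $p$ pairs. Apply Lemma \ref{th:change} to everything after the first block,
with the second block as $\w$. This yields a braid $\gamma$ such that
\[
\y_M \cdot \beta'\gamma = (\bb,\bb,[a,\dots,a]).
\]
The braid $\gamma$ commutes with $f$, and neither $\beta'$ nor $\gamma$ involves the first
block. Conjugating Lemma \ref{th:local} by $\beta'\gamma$ gives
\[
\Delta^2 \geq (t^4e^{-2p})^{(i)} \prod_{j \neq 0,i} (\beta e^p \beta^{-1})^{(j)}.
\]
Finally $\beta e^p\beta^{-1} \geq \beta s_1^p \beta^{-1} = \lambda^p$ on $\bb$.
\end{proof}

Thus one full twist, at the price of a deficit on one copy of $\bb$, supplies a large
power of any chosen standard half-twist on all the other copies except the zeroth.
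The number of different half-twists needed to pay for a deficit does not depend on $M$.

\begin{prop} \label{th:power}
For all sufficiently large $M$, one has $\Delta^{2M} \geq 1$ on $\y_M$. The number of cubes
used is $O(M^2)$.
\end{prop}

\begin{proof}
Let $\Lambda$ be the list $s_1,s_1,\dots,s_m,s_m$, followed by four copies of the list
$\ell_1,\dots,\ell_L$ from Lemma \ref{th:deficit}. Suppose that $M \geq 2|\Lambda|$. Choose
a sequence $\lambda_1,\dots,\lambda_M$ of standard half-twists for $\bb$ which begins with
two copies of $\Lambda$.

Apply Lemma \ref{th:spread} with $\lambda = \lambda_i$ for $i = 1,\dots,M$, and multiply the
results in this order. Braids on different copies commute, so
\[
\Delta^{2M} \geq \prod_{j=1}^M g_j^{(j)}, \qquad
g_j = \lambda_1^p \cdots \lambda_{j-1}^p \cdot t^4e^{-2p} \cdot
\lambda_{j+1}^p \cdots \lambda_M^p.
\]
It remains to show that $g_j \geq 1$ on $\bb$. At least one of the two copies of $\Lambda$
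does not include the position $j$, and hence lies entirely on one side of it. Discard
all the $\lambda$'s outside that copy, and lower each $\ell_r^p$ in it to $\ell_r$. This
shows that $g_j$ is $\geq$ the product of $t^4e^{-2p}$ and
$e^{2p}(\ell_1 \cdots \ell_L)^4$, in one of the two possible orders. The two products are
conjugate in $\Stab(\bb)$. Since $t$ is central in $\Br_{2m}$,
\[
t^4e^{-2p} \cdot e^{2p}(\ell_1 \cdots \ell_L)^4 = (t\,\ell_1 \cdots \ell_L)^4 \geq 1.
\]
If Lemma \ref{th:deficit} uses $\kappa_0$ cubes, we have used $M(6mp + 4\kappa_0)$ in all.
\end{proof}

\section{Branch curves}

\subsection{}
To pass from a power of the full twist to the full twist itself, we repeat the whole
configuration again.

\begin{theorem} \label{th:groups}
Let $G$ be a group generated by involutions $a,b_1,\dots,b_l$, $l \geq 1$, such that each
$ab_i$ has order three. There is a constant $C$ such that the following holds for
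infinitely many $d$. There is an irreducible symplectic curve $D \subset \CP^2$ of degree
$d$, with at most $Cd^{4/3}$ ordinary cusps and no other singularities, and a surjection
\[
\rho: \pi_1(\CP^2 \setminus D) \longrightarrow G.
\]
It takes meridians to conjugates of $a$, and the two local generators at any cusp to
distinct involutions in a conjugate of some $\langle a,b_i \rangle$.
\end{theorem}

\begin{proof}
Take $M = 4^r$ so large that Proposition \ref{th:power} applies. Let $\y$ consist of $2^r$
copies of $\y_M$. It is closed, its entries generate $G$, and its length is
$d = 2^r \cdot 2m(M+1)$. With $g = h = 1$, Lemma \ref{th:double} says that the full twist
on $(\w,\w)$ is $\geq$ the fourth power of the full twist on the first $\w$. Applying this
$r$ times, we find that on $\y$,
\[
\Delta_d^2 \geq \big(\Delta_{2m(M+1)}^2\big)^{4^r} \geq 1.
\]
The first inequality uses no cubes, and the second uses $O(M^2)$. Since $d \geq M^{3/2}$,
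Proposition \ref{th:realize} completes the proof.
\end{proof}

\begin{theorem} \label{th:chisini}
Let $N_1,\dots,N_k \geq 3$ be integers, not necessarily distinct. There is an irreducible
symplectic curve $D \subset \CP^2$, whose only singularities are ordinary cusps, which is
the branch curve of pairwise inequivalent symplectic coverings $X_r \to \CP^2$ of degree
$N_r$, for $r = 1,\dots,k$. If $N_r \neq N_{r'}$, then $X_r$ and $X_{r'}$ are not homotopy
equivalent.
\end{theorem}

\begin{proof}
In $S_{N_1} \times \cdots \times S_{N_k}$ take $a = ((12),\dots,(12))$. Let $b_1,\dots,b_l$
be all the elements each of whose coordinates is a transposition moving exactly one of
$1,2$. Then every $ab_i$ has order three. Let $G$ be the subgroup generated by $a$ and the
$b_i$, and take $(D,\rho)$ from Theorem \ref{th:groups}.

Write $\rho_r$ for the $r$-th coordinate of $\rho$. It is onto, because the transpositions
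$(1j)$ generate $S_{N_r}$, and it takes meridians to transpositions. Projection to the
$r$-th coordinate is injective on each $\langle a,b_i \rangle$. So $\rho_r$ takes the local
generators at a cusp to non-commuting transpositions. Therefore it defines a symplectic
covering $X_r \to \CP^2$ of degree $N_r$, with branch curve $D$.

For $r \neq r'$, there are $b_i,b_j$ which agree in the $r$-th coordinate, but whose
$r'$-th coordinates are $(13)$ and $(23)$. Hence $\rho_r$ and $\rho_{r'}$ have different
kernels, and the coverings are inequivalent. Finally, if $D$ has genus $g$ and $\kappa$
cusps, the Euler characteristic of $X_r$ is $3N_r + 2g - 2 - \kappa$
\cite[\S 3.2]{auroux04}. This proves the last statement.
\end{proof}

\subsection{}
To see the construction in the first case covered by Chisini's conjecture, take
$N_1 = N_2 = 5$. Three $b_i$ are enough:
\begin{align*}
a &= ((12),(12)), & b_1 &= ((13),(13)), \\
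b_2 &= ((14),(14)), & b_3 &= ((15),(25)).
\end{align*}
The two coverings are told apart by $b_1$ and $b_3$. The corresponding vanishing cycles meet
in one point in the first covering, and are disjoint in the second. Two branches of $D$
carrying $b_1$ and $b_3$ can therefore meet neither in a cusp nor in a node. Their crossings
are the ones which Lemma \ref{th:detour} replaces by negative half-twists, and which
Proposition \ref{th:power} then pays for.

\begin{remark}
By a theorem of Nori \cite{nori}, the complement of an irreducible algebraic plane curve of
degree $d$, with $\nu$ nodes, $\kappa$ cusps and no other singularities, has abelian
fundamental group whenever $d^2 > 6\kappa + 2\nu$. The groups in Theorem \ref{th:groups} are
nonabelian, while $\nu = 0$ and $\kappa/d^2 \to 0$. So Nori's theorem also fails for
symplectic curves, and cannot be repaired by changing the constant $6$. In particular, for
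large $d$ none of our curves is isotopic to an algebraic one.
\end{remark}

\end{document}
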